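\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}

\newcommand{\har}{\!\upharpoonright\!}
\newcommand{\cantor}{2^\omega}
\newcommand{\leT}{\leq_T}
\newcommand{\geT}{\geq_T}
\newcommand{\eqT}{\equiv_T}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\newtheorem*{fact}{Fact}

\theoremstyle{definition}
\newtheorem*{claim}{Claim}

\title{A randomness dichotomy for Turing invariant functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  Martin's conjecture predicts a pointwise form of the Solecki
  dichotomy: on a cone, a Turing invariant Borel function $f$ is
  either covered by countably many continuous functions, or satisfies
  $x\oplus f(x)\geT x'$. We prove this up to randomness. If the first
  alternative fails, then on a cone $x\oplus f(x)\eqT x\oplus a$ for
  some $a$ which is Martin-L\"of random relative to $x$. We assume no
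  uniformity, no monotonicity and no bound on the rank of $f$. In
  particular, there is no invariant Borel choice of minimal covers, of
  generic extensions, or of solutions to Post's problem.
\end{abstract}

\maketitle

\section{Introduction}

Sacks \cite{Sacks} asked whether Post's problem has a degree invariant
solution. Martin's conjecture grew out of this question. A function
$f:\cantor\to\cantor$ is \textit{Turing invariant} if $x\eqT y$
implies $f(x)\eqT f(y)$, and a \textit{cone} is a set of the form
$\{x:x\geT z\}$. For Borel functions the conjecture says that an
invariant function is, on a cone, either constant in degree or
equivalent to an iterate $x^{(\alpha)}$ of the jump (see \cite{MSS}).

The bottom step of this picture has a counterpart in descriptive set
theory. Solecki's dichotomy \cite{Sol}, as extended by Zapletal
\cite{Zap} and by Pawlikowski and Sabok \cite{PS}, says that a Borel
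function which is not covered by countably many continuous functions
contains a topological copy of one fixed function. That function is a
form of the Turing jump \cite{Lutz}. Now, $f$ is so covered on some
cone exactly when $f(x)\leT x$ on some cone, and Martin's conjecture
predicts that every other invariant Borel function satisfies
$x\oplus f(x)\geT x'$ on a cone. Solecki's dichotomy does not give
this, because the points of the copy need not compute the embedding.

Call $y$ a \textit{random extension of $x$} if $y\eqT x\oplus a$ for
some $a$ which is Martin-L\"of random relative to $x$ (for short,
\textit{$x$-random}). By the Ku\v{c}era--G\'acs theorem, every
$y\geT x'$ is a random extension of $x$. Our main result is that this
consequence of the prediction is true.

\begin{theorem}\label{main}
  If $f:\cantor\to\cantor$ is a Turing invariant Borel function, then
  exactly one of the following holds:
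  \begin{itemize}
  \item $f(x)\leT x$ for all $x$ in a cone,
  \item $x\oplus f(x)$ is a random extension of $x$ for all $x$ in a
    cone.
  \end{itemize}
  In $\mathrm{ZF}+\mathrm{DC}+\mathrm{AD}$ the same is true of every
  Turing invariant function.
\end{theorem}

Much is known about random extensions, and Theorem \ref{main} transfers
it to invariant functions. Here are some examples.

\begin{corollary}
  Let $f$ be a Turing invariant Borel function with $f(x)>_Tx$ on a
  cone. Then for all $x$ in a cone:
  \begin{itemize}
  \item[(a)] $f(x)$ is not a minimal cover of $x$,
  \item[(b)] $f(x)$ computes a function which is diagonally
    noncomputable relative to $x$, and $f(x)\not\leT x\oplus g$
    whenever $g$ is $1$-generic relative to $x$,
  \item[(c)] if $f(x)$ has the degree of a set which is c.e.\ in $x$,
    or $n$-REA in $x$ for some $n<\omega$, then $f(x)\geT x'$,
  \item[(d)] if $f(x)$ computes an $x$-c.e.\ set which is not
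    $K$-trivial relative to $x$, or has PA degree relative to $x$,
    then $f(x)\geT x'$.
  \end{itemize}
\end{corollary}

Indeed, each item holds for every random extension of $x$ in place of
$f(x)$, by the relativized form of a known theorem. Item (a) follows
from van Lambalgen's theorem, applied to the two halves of $a$, and (b)
is due to Ku\v{c}era and to Demuth and Ku\v{c}era (see \cite{DH}). Item
(c) follows from (b) by Arslanov's completeness criterion and its
extension in \cite{JLSS}. The two parts of (d) are proved in \cite{HNS}
and \cite{Ste}. Sacks's question is the c.e.\ case of (c), so its
answer is negative.

The prediction itself was proved for uniformly invariant c.e.\
operators by Lachlan \cite{Lac}, for all uniformly invariant functions
by Steel \cite{Steel}, and for order preserving functions by Slaman and
Steel \cite{SS}. Little was known about functions strictly above the
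identity without such hypotheses. The closest result is that of Downey
and Shore \cite{DS}, who showed that an invariant solution to Post's
problem would be low$_2$ or high$_2$. Below the identity, Slaman and
Steel \cite{SS} proved that an invariant function with $f(x)\leT x$ is,
on a cone, constant in degree or equivalent to $x$. So for every Borel
counterexample $f$ to Martin's conjecture, $x\oplus f(x)$ is a random
extension of $x$ on a cone. For progress on the other part of the
conjecture see Lutz and Siskind \cite{LS}. The related universality
problem is the subject of the recent preprint \cite{NU}. We use nothing
from it, and we make no priority claim for our auxiliary lemmas.

Theorem \ref{main} is deduced from the following statement, which needs
no determinacy. Note that the measure does not depend on the function.

\begin{theorem}\label{measure}
  For every real $z$ there is a Borel probability measure $\mu$,
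  concentrated on the cone above $z$, with the following property. If
  $f$ is Turing invariant and $\mu$-measurable, then either
  $f(x)\leT x$ for $\mu$-almost all $x$, or $x\oplus f(x)$ is a random
  extension of $x$ for $\mu$-almost all $x$.
\end{theorem}

We do not prove the full prediction. It remains open whether an
invariant function can choose, on a cone, random extensions which do
not compute $x'$, and we say nothing about functions which already
compute the jump. Theorem \ref{measure} cannot be improved in this
respect. For any $\mu$ and Lebesgue almost every $a$, the constant
function with value $a$ satisfies its second alternative, while
$x\oplus a\not\geT x'$ for $\mu$-almost all $x$.

The proof has two parts. First we show that on a Bernoulli shift an
invariant function adds to its argument nothing but one fixed point of
the Hilbert cube. This is done by majority voting through random
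intermediate points, an idea taken from the self-correction of programs
\cite{BLR}. The use of two commuting groups with spectral gap was
suggested by Popa's superrigidity theorem \cite{Popa}, which we do not
apply. The degrees of points of the Hilbert cube were introduced by
Miller \cite{Mil}, and brought into decomposition problems in
\cite{GKN}. Second, we choose the Bernoulli shift so that every point
of the cube looks random from it. This adapts Levin's construction of a
neutral measure \cite{Lev} and the Levin--Kautz conversion between
measures (see \cite{DH}). Neutral measures were related to continuous
degrees by Day and Miller \cite{DM}, and applied to c.e.\ sets by Day
and Reimann \cite{DR}.

\section{Notation}

A \textit{real} is an element of $\cantor$. For a real $u$ we write
$\bar u$ for the set of its finite initial segments, and for
$\sigma\in2^{<\omega}$ we put $[\sigma]=\{u:\sigma\subseteq u\}$. A
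\textit{functional} is a Turing functional. Given a finite string as an
oracle, it diverges if it asks about a bit beyond that string. A
computation with $n$ steps asks only about the first $n$ bits. We write
$\Phi(\upsilon)\supseteq\tau$ if $\Phi$ with oracle $\upsilon$
converges to $\tau(i)$ on each $i<|\tau|$.

Let $H=[0,1]^\omega$ be the Hilbert cube and $P(H)$ the compact space
of Borel probability measures on $H$. For $c\in H$ let
$$N(c)=\{(i,q,q')\in\omega\times\mathbb Q\times\mathbb Q:\ q<c(i)<q'\}.$$
A real \textit{computes $c$} if $N(c)$ is c.e.\ in it. A real computes
a measure on a Cantor space if it computes the sequence of the measures
of clopen sets. We write $\leq_e$ for enumeration reducibility. We need
one direction of the characterization of the continuous degrees by
Andrews, Igusa, Miller and Soskova.

\begin{fact}[\cite{AIMS}]
  Let $E\subseteq\omega$. Suppose that there is an infinite tree
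  $\mathcal T\subseteq2^{<\omega}$ such that
  $2^{<\omega}\setminus\mathcal T\leq_eE$ and $E$ is c.e.\ in every
  branch of $\mathcal T$. Then $E\equiv_eN(c)$ for some $c\in H$.
\end{fact}

A number in $[0,1]$ is $x$-random if its binary expansion is, and we
identify the two. Let $\langle U^x_n:n\geq1\rangle$ be a universal
oracle Martin-L\"of test on $[0,1]$, and let $\mathbf t(x,a)$ be the
number of $n$ with $a\in U_n^x$. Then
$\mathbf t:\cantor\times[0,1]\to[0,\infty]$ is lower semicontinuous,
$\int_0^1\mathbf t(x,a)\,da\leq1$ for all $x$, and
$\mathbf t(x,a)<\infty$ implies that $a$ is $x$-random.

Let $\Gamma=\Gamma_0\times\Gamma_1$, where both factors are free groups
on two generators, regarded as subgroups of $\Gamma$. For $j<2$ let
$S_j$ consist of $1$, the generators of $\Gamma_j$ and their inverses.
Write $|g|$ for the word length, and $\pi^j_k$ for the distribution of
the product of $k$ independent uniformly chosen elements of $S_j$. Put
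$\pi_k=\pi_k^0$.

Fix a computable enumeration $\gamma_0,\gamma_1,\ldots$ of $\Gamma$
without repetitions, and use it to identify
$X=2^{\omega\times\Gamma}$ with $\cantor$. The group acts on $X$ by
$(gx)(i,\gamma)=x(i,g^{-1}\gamma)$. The action is computable, so
$gx\eqT x$.

\section{The dichotomy}

This section contains the proofs of Theorems \ref{main} and
\ref{measure}. We start with a way of merging countably many reductions
into one.

\begin{lemma}\label{merge}
  Let $\nu$ be a Borel probability measure on $\cantor$, let
  $B\subseteq\cantor$ and $U,V:\cantor\to\cantor$ be Borel, and let
  $\varepsilon>0$. If $V(y)\leT y\oplus U(y)$ for almost all $y\in B$,
  then a single functional computes $V(y)$ from $y\oplus U(y)$ for all
  $y\in B$ outside a set of measure less than $\varepsilon$. The same
  holds with ``c.e.\ in'' in place of $\leT$.
\end{lemma}

\begin{proof}
  The least index which works at $y$ is a Borel function of $y$.
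  Outside a set of measure less than $\varepsilon$ it agrees with a
  continuous function from $\cantor$ to $\omega$, and every such
  function is computable.
\end{proof}

\subsection{Product measures}

For $p\in H$ let $\mu_p$ be the measure on $X$ under which the bits
$x(i,\gamma)$ are independent and $x(i,\gamma)=1$ with probability
$p(i)$. It is $\Gamma$-invariant, it depends continuously on $p$, and
it is computed by every real which computes $p$. Put
$\rho=(1+2\sqrt3)/5<1$.

\begin{lemma}\label{gap}
  Let $p\in H$ and $\mu=\mu_p$.
  \begin{itemize}
  \item[(a)] Almost every $x$ computes $p$.
  \item[(b)] For Borel $B\subseteq X$, $j<2$, $k<\omega$ and
    $\delta>0$,
    $$\mu\big\{x:\ |\pi_k^j\{g:gx\in B\}-\mu(B)|\geq\delta\big\}
    \leq\rho^{2k}\mu(B)/\delta^2 .$$
    In particular, the action of $\Gamma$ is ergodic.
  \end{itemize}
\end{lemma}

\begin{proof}
  (a) The average of $x(i,\gamma_l)$ over $l<16^n$ differs from $p(i)$
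  by $2^{-n}$ or more with probability at most $4^{-n}$. For almost
  every $x$ this happens for only finitely many pairs $i\leq n$.

  (b) The normalized products
  $\prod_{(i,\gamma)\in K}(x(i,\gamma)-p(i))$, where $K$ is a nonempty
  finite subset of $\{i:0<p(i)<1\}\times\Gamma$, form an orthonormal
  basis of the space $L^2_0(\mu)$ of functions with mean zero. Since
  $\Gamma$ is torsion free, it permutes this basis freely. So
  $L^2_0(\mu)$ is a sum of copies of the regular representation of
  $\Gamma_j$. By Kesten's theorem \cite{Kes}, averaging over $S_j$ has
  norm $\rho$ in that representation. Apply the $k$-th power of the
  averaging operator to $1_B-\mu(B)$ and use Chebyshev's inequality.
\end{proof}

Until the end of Section \ref{sec:guess} we fix $p\in H$, the measure
$\mu=\mu_p$ and a Borel function $f:X\to\cantor$. We put
$F(x)=x\oplus f(x)$ and assume that
\begin{equation}\label{inv}
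  F(gx)\eqT F(x)\quad\mbox{for all }g\in\Gamma
  \mbox{ and almost all }x.
\end{equation}

\subsection{Transport}

The reductions in (\ref{inv}) may depend on $g$ and $x$ in any way. On
a large set they can be replaced with reductions which depend only on
$g$, and do so computably.

\begin{lemma}\label{transport}
  For every $\varepsilon>0$ there are a Borel set $A\subseteq X$ with
  $\mu(A)>1-\varepsilon$ and a computable family of functionals
  $\langle\Psi_g:g\in\Gamma_0\rangle$ such that
  $$\Psi_g(F(x))=F(gx)\quad\mbox{whenever }x,gx\in A.$$
\end{lemma}

\begin{proof}
  By induction on $k\geq1$ we define Borel sets $A_k$ and functionals
  $\Psi_g^k$, for $g\in\Gamma_0\cup\Gamma_1$ with $|g|\leq k$, so that
  \begin{equation}\label{ind}
    \Psi_g^k(F(x))=F(gx)\quad\mbox{whenever }x,gx\in A_k.
  \end{equation}
  Write $\delta_k=\mu(X\setminus A_k)$. For $k=1$ use Lemma
  \ref{merge}, and make $\delta_1$ so small that
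  $$\delta_1\prod_{k\geq1}(1+4608\rho^{2k})<\min(\varepsilon,1/16).$$

  Let $A_{k+1}$ be the set of all $x\in A_k$ such that
  $$\pi_k^j\{h:hsx\notin A_k\}<1/8\quad\mbox{for all }j<2
  \mbox{ and }s\in S_0\cup S_1.$$
  These are $18$ conditions. As long as $\delta_k\leq1/16$, each fails
  on a set of measure at most $256\rho^{2k}\delta_k$, by Lemma
  \ref{gap}(b). Hence $\delta_{k+1}\leq(1+4608\rho^{2k})\delta_k$, and
  $\sup_k\delta_k<\min(\varepsilon,1/16)$.

  Let $g\in\Gamma_i$ with $|g|\leq k+1$. Write $g=g's$ with $s\in S_i$,
  $g'\in\Gamma_i$ and $|g'|\leq k$, and put $j=1-i$. For
  $h\in\Gamma_j$ with $|h|\leq k$ let
  $$Q_h=\Psi^k_{h^{-1}}\circ\Psi^k_{g'}\circ\Psi^k_s\circ\Psi^k_h.$$
  On oracle $u$ and input $n$, the functional $\Psi_g^{k+1}$ waits for
  a value $v$ such that $\pi^j_k\{h:Q_h(u)(n)\!\downarrow\,=v\}>1/2$,
  and returns it.

  Suppose that $x,gx\in A_{k+1}$. Since $h$ commutes with $s$ and $g'$,
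  the four factors of $Q_h$ correspond to the steps of the path
  $$x,\quad hx,\quad hsx,\quad hgx,\quad gx.$$
  Each of the three inner points lies outside $A_k$ with
  $\pi_k^j$-probability less than $1/8$. So by (\ref{ind}) we have
  $Q_h(F(x))=F(gx)$ with probability greater than $5/8$. Thus
  $\Psi_g^{k+1}(F(x))=F(gx)$.

  The functionals $\Psi^k_g$ are obtained effectively from the finitely
  many $\Psi^1_s$. Put $A=\bigcap_kA_k$ and $\Psi_g=\Psi_g^{|g|+1}$.
\end{proof}

\subsection{Exchange}

Next we pass from one orbit to another.

\begin{lemma}\label{exchange}
  $F(y)\leT F(x)\oplus y$ for $\mu\times\mu$-almost all $(x,y)$.
\end{lemma}

\begin{proof}
  Take $A$ and $\Psi_g$ from Lemma \ref{transport} with
  $\varepsilon=1/32$. By a \textit{sketch} we mean a sequence of
  continuous maps $D_n:X\to2^n$ such that
  $$\mu\{y:D_n(y)\neq F(y)\har n\}<7\varepsilon\quad\mbox{for all }n.$$
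  Each $D_n$ is a finite object.

  \begin{claim}
    For almost all $x\in A$, the real $F(x)$ computes a sketch.
  \end{claim}

  \begin{proof}[Proof of Claim]
    List computably all continuous maps $G_l:X\to2^{n_l}$, $l<\omega$,
    and put $B_l=\{y:G_l(y)\neq F(y)\har n_l\}$. By Lemma \ref{gap}(b),
    for almost every $x$ there is $k$ such that for all $l$
    $$|\pi_{k+l}\{g:gx\in B_l\}-\mu(B_l)|<\varepsilon
    \quad\mbox{and}\quad\pi_{k+l}\{g:gx\notin A\}<2\varepsilon .$$
    Indeed, a given $k$ fails on a set of measure at most
    $2\varepsilon^{-2}\sum_l\rho^{2(k+l)}$, which tends to $0$. Fix
    such an $x\in A$ and its $k$. Say that $l$ is \textit{accepted} if
    $$\pi_{k+l}\{g:\Psi_g(F(x))\supseteq G_l(gx)\}>1-4\varepsilon.$$
    The set of accepted $l$ is c.e.\ in $F(x)$. Recall that
    $\Psi_g(F(x))=F(gx)$ when $gx\in A$. So if
    $\mu(B_l)\leq\varepsilon$, then $l$ is accepted. Conversely, if $l$
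    is accepted, then $\pi_{k+l}\{g:gx\in B_l\}<6\varepsilon$, and so
    $\mu(B_l)<7\varepsilon$. For every $n$ there is $l$ with $n_l=n$
    and $\mu(B_l)\leq\varepsilon$. Let $D_n=G_l$ for the first accepted
    $l$ with $n_l=n$ that appears.
  \end{proof}

  \begin{claim}
    If a real $u$ computes $\mu$ and a sketch, then
    $F(y)\leT u\oplus y$ for almost all $y\in A$.
  \end{claim}

  \begin{proof}[Proof of Claim]
    Fix an integer $\kappa$ with $\rho^{2\kappa}\leq1/4$. Given
    $l\geq1$, we describe an attempt to compute $F(y)\har l$. Put
    $k=\kappa l$. Say that $n$ \textit{yields $\tau\in2^l$ at $y$} if
    $$\pi_k\big\{g:\Psi_{g^{-1}}(D_n(gy))\supseteq\tau
    \mbox{ within $n$ steps}\big\}>1/2.$$
    There is at most one such $\tau$. The set $C_n$ of those $y$ at
    which $n$ yields some string is clopen, and $u$ computes it from
    $n$ and $l$. Let
    $$Z_n=\big\{y:\ \pi_k\{g:gy\notin A\mbox{ or }
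    D_n(gy)\neq F(gy)\har n\}\geq1/2\big\}.$$
    The condition on $gy$ defines a set of measure less than
    $8\varepsilon=1/4$. So $\mu(Z_n)\leq4^{1-l}$, by Lemma
    \ref{gap}(b).

    Let $y\in A\setminus Z_n$. With $\pi_k$-probability greater than
    $1/2$ we have $gy\in A$ and $D_n(gy)\subseteq F(gy)$, and for such
    $g$ every output of $\Psi_{g^{-1}}(D_n(gy))$ agrees with $F(y)$.
    Hence $n$ can yield only $F(y)\har l$ at $y$. It does yield this
    string if $n$ is so large that the finitely many computations
    $\Psi_{g^{-1}}(F(gy))\har l$, for $|g|\leq k$ and $gy\in A$, halt
    within $n$ steps. The last condition holds at each $y\in A$ for all
    large $n$. Therefore
    $$\limsup_n\mu(A\setminus C_n)\leq4^{1-l}.$$

    We cannot afford to use every $n$, so we select a few. Having
    selected $n_0,\ldots,n_{i-1}$, search for $n_i$ such that
    $$\mu\big(C_{n_i}\setminus(C_{n_0}\cup\cdots\cup
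    C_{n_{i-1}})\big)>2^{-l}.$$
    This search is effective in $u$, and it succeeds at most $2^l$
    times. If $C$ is the union of the selected sets, then
    $\mu(C_n\setminus C)\leq2^{-l}$ for all $n$. So
    $\mu(A\setminus C)\leq4^{1-l}+2^{-l}$.

    The attempt waits for $i$ with $y\in C_{n_i}$ and returns the
    string which $n_i$ yields at $y$. It returns $F(y)\har l$ if
    $y\in(A\cap C)\setminus\bigcup_iZ_{n_i}$. The remaining points of
    $A$ have measure at most
    $$4^{1-l}+2^{-l}+2^l\cdot4^{1-l}\leq9\cdot2^{-l}.$$
    By the Borel--Cantelli lemma, for almost every $y\in A$ the attempt
    succeeds for all large $l$.
  \end{proof}

  Almost every $F(x)$ computes $\mu$, by Lemma \ref{gap}(a). So the
  Borel set $\{(x,y):F(y)\leT F(x)\oplus y\}$ has measure at least
  $\mu(A)^2$. By (\ref{inv}) it is invariant, modulo a null set, under
  the ergodic action of $\Gamma\times\Gamma$. Hence it is conull.
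\end{proof}

\subsection{Guesses}\label{sec:guess}

Lemma \ref{exchange} says that almost all values of $F$ carry the same
information beyond their arguments. We now isolate this information.

\begin{lemma}\label{point}
  There is $c\in H$ such that for almost all $x$
  \begin{itemize}
  \item $F(x)$ computes $c$,
  \item every real which computes $x$ and $c$ computes $F(x)$.
  \end{itemize}
\end{lemma}

\begin{proof}
  By Lemmas \ref{exchange} and \ref{merge} there is a functional $\Phi$
  with two oracles such that the set
  $$R=\{(x,y):\Phi(F(x),y)=F(y)\}$$
  has measure greater than $1-1/400$. Let $B$ be the set of those $x$
  for which both $\{y:(x,y)\in R\}$ and $\{y:(y,x)\in R\}$ have measure
  greater than $0.9$. By Markov's inequality, $\mu(B)>0.95$.

  For a set $V$ of strings, a string $\sigma$ and a real $y$ put
  $$\Phi[V,\sigma]=\{\tau:\exists\upsilon\in V\
  \Phi(\upsilon,\sigma)\supseteq\tau\},\qquad
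  \Phi[V,y]=\bigcup_n\Phi[V,y\har n].$$
  Thus $\Phi[\overline{F(x)},y]=\overline{F(y)}$ for $(x,y)\in R$.

  A \textit{guess} is a Borel map $W$ which assigns a set of strings to
  each $x\in X$. It is \textit{right at $x$} if $W(x)=\overline{F(x)}$.
  A set $E$ of pairs of strings is also regarded as the guess
  $E(y)=\{\tau:\exists n\ (y\har n,\tau)\in E\}$. For a guess $W$ put
  $$M_\theta W=\big\{(\sigma,\tau):\
  \mu\{x:\tau\in\Phi[W(x),\sigma]\}>\theta\big\},$$
  and write $M=M_{0.5}$. These operations are monotone in $W$.
  Moreover:
  \begin{itemize}
  \item[(i)] if $W$ is right on a set of measure greater than $0.9$ and
    $0.5\leq\theta\leq0.8$, then $M_\theta W$ is right on $B$,
  \item[(ii)] if $W=W'$ on a set of measure at least $0.8$, then
    $M_{0.7}W\subseteq MW'$.
  \end{itemize}
  Item (ii) is immediate. For (i), note that if $y\in B$, then
  $\Phi[W(x),y]=\overline{F(y)}$ for a set of $x$ of measure greater
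  than $0.8$.

  Let $W_0$ be the guess which is right on $B$ and empty elsewhere, and
  let
  $$E=\bigcup_{n\geq1}M^nW_0.$$
  By (i), each $M^nW_0$ is right on $B$, and hence so is $E$. Let $E^*$
  be the join of $E$ and $N(p)$, coded as a subset of $\omega$.

  \begin{claim}
    $E^*$ is c.e.\ in $F(x)$ for almost all $x\in B$.
  \end{claim}

  \begin{proof}[Proof of Claim]
    Let $x\in B$ compute $p$. The guess $W(y)=\Phi[\overline{F(x)},y]$
    is right on a set of measure greater than $0.9$, so it agrees with
    $W_0$ on a set of measure greater than $0.85$. Put $E'=M_{0.7}W$.
    By (i) we have $W_0(y)\subseteq E'(y)$ for all $y$, and by (ii) we
    have $E'\subseteq MW_0$. Therefore
    $$M^nW_0\subseteq M^nE'\subseteq M^{n+1}W_0\quad\mbox{for }n\geq1,$$
    and $E=\bigcup_{n\geq1}M^nE'$. The $\mu$-measure of an
    $F(x)$-c.e.\ open set can be approximated from below effectively in
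    $F(x)$. So $E'$ and the sets $M^nE'$ are uniformly c.e.\ in $F(x)$.
  \end{proof}

  \begin{claim}
    $E^*\equiv_eN(c)$ for some $c\in H$.
  \end{claim}

  \begin{proof}[Proof of Claim]
    By the previous claim and Lemma \ref{merge}, there are a c.e.\
    operator $\Theta$ and a Borel set $B'\subseteq B$ such that
    $\mu(B')>0.9$ and $\Theta(F(x))=E^*$ for $x\in B'$. Consider the
    closed set
    $$Y=\{(x,u)\in X\times\cantor:E(x)\subseteq\bar u\}.$$
    Let $\mathcal K$ be the set of probability measures $\lambda$ on
    $X\times\cantor$ which have first marginal $\mu$ and satisfy
    $\lambda(Y)\geq0.9$. It contains the image of $\mu$ under
    $x\mapsto(x,F(x))$.

    Let $\lambda\in\mathcal K$. The set $Y\cap(B'\times\cantor)$ has
    $\lambda$-measure greater than $0.8$, and all its points satisfy
    $u=F(x)$. Hence
    $$E^*=\big\{n:\lambda\{(x,u):n\in\Theta(u)\}>1/2\big\},$$
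    and $E^*$ is c.e.\ in every real which computes $\lambda$.

    Let a real $w$ code the function which assigns to the $i$-th clopen
    subset of $X\times\cantor$ the number whose binary expansion is the
    $i$-th column of $w$. This function fails to define a member of
    $\mathcal K$ exactly when one of the following happens:
    \begin{itemize}
    \item it is not finitely additive with total mass $1$,
    \item its value on some clopen $C\times\cantor$ differs from
      $\mu(C)$,
    \item its value exceeds $0.1$ on a finite union of rectangles
      $[\sigma]\times[\upsilon]$, in each of which $\upsilon$ is
      incompatible with some $\tau$ such that $(\sigma,\tau)\in E$.
    \end{itemize}
    Each of these is witnessed effectively by an initial segment of $w$
    together with a finite subset of $E^*$. The strings which extend no
    such initial segment form a tree $\mathcal T$ with
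    $2^{<\omega}\setminus\mathcal T\leq_eE^*$. Its branches are the
    codes of the members of $\mathcal K$. So the Fact applies.
  \end{proof}

  For almost all $x\in B$, the real $F(x)$ enumerates $E^*$, and so it
  computes $c$. If $x\in B$ and a real computes $x$ and $c$, then it
  enumerates $E(x)=\overline{F(x)}$, and so it computes $F(x)$. By
  (\ref{inv}) and ergodicity, both properties pass from $B$ to almost
  all of $X$.
\end{proof}

\subsection{Intervals}

So far $p$ was arbitrary. From now on fix a real $z$ and a computable
list $\varphi_0,\varphi_1,\ldots$ of all monomials in the coordinates
of $H$. For $m\in P(H)$ define $p_m\in H$ by
$$p_m(3i)=z(i),\qquad p_m(3i+1)=1/2,\qquad
p_m(3i+2)=\int\varphi_i\,dm,$$
and write $\mu_m$ for $\mu_{p_m}$. The map $m\mapsto\mu_m$ is
continuous, and $\mu_m$-almost every $x$ computes $p_m$ and hence $z$.
By the effective Weierstrass theorem, the $m$-measure of an effectively
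open subset of $H$ can be approximated from below using $p_m$.

For $x\in X$ let $r_j(x)\in[0,1]$ be the number with binary expansion
$\langle x(3j+1,\gamma_l):l<\omega\rangle$. Under each $\mu_m$, the
numbers $r_j$ are independent and uniformly distributed. We use them to
turn points of $H$ into reals. Define $b(c,x)\in\cantor$ by
$$b(c,x)(\langle i,n\rangle)=1\quad\mbox{iff}\quad
c(i)>r_{\langle i,n\rangle}(x),$$
and let $m_x$ be the image of $m$ under $b(\cdot,x)$.

Call a triple $(c,m,x)$ \textit{regular} if
\begin{itemize}
\item for each $i$, the set $\{r_{\langle i,n\rangle}(x):n<\omega\}$ is
  dense in $[0,1]$,
\item for all $i$ and $n$, the set
  $\{d\in H:d(i)=r_{\langle i,n\rangle}(x)\}$ is $m$-null and does not
  contain $c$.
\end{itemize}
For all $c$ and $m$, the triple $(c,m,x)$ is regular for $\mu_m$-almost
all $x$, since each marginal of $m$ has only countably many atoms.

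\begin{lemma}\label{regular}
  Let $(c,m,x)$ be regular.
  \begin{itemize}
  \item[(a)] The map $b(\cdot,x)$ is injective, and a real $u\geT x$
    computes $c$ if and only if it computes $b(c,x)$.
  \item[(b)] If $x$ computes $p_m$, then $x$ computes $m_x$.
  \item[(c)] The map $b$ is continuous at $(c,x)$, and for each
    $\sigma$ the map $(m',x')\mapsto m'_{x'}[\sigma]$ is continuous at
    $(m,x)$.
  \end{itemize}
\end{lemma}

\begin{proof}
  By density, $x$ and $b(d,x)$ locate each coordinate of any $d\in H$
  with arbitrary precision. Conversely, each bit of $b(c,x)$ is decided
  by a strict inequality. This gives (a) and the first part of (c).

  Let $O_\sigma(x')$ be the open set of all $d\in H$ such that, for
  $\langle i,n\rangle<|\sigma|$, the coordinate $d(i)$ is strictly
  above $r_{\langle i,n\rangle}(x')$ if $\sigma(\langle i,n\rangle)=1$
  and strictly below it otherwise. Then
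  $m'(O_\sigma(x'))\leq m'_{x'}[\sigma]$. The left side is lower
  semicontinuous in $(m',x')$, and it can be approximated from below
  using $p_{m'}$ and $x'$. At $(m,x)$ these lower bounds add up to $1$
  over the strings of any given length. So there they are exact, and
  they also provide upper bounds. This gives (b) and the rest of (c).
\end{proof}

For a probability measure $\nu$ on $\cantor$ and a string $\sigma$, let
$s$ be the measure of the set of reals lexicographically to the left of
$[\sigma]$, and put $J(\sigma,\nu)=[s,s+\nu[\sigma]]$. These intervals
shrink as $\sigma$ grows, and for incompatible strings they have
disjoint interiors. Define
$$I(c,m,x)=\bigcap_nJ\big(b(c,x)\har n,\ m_x\big).$$
This is a nonempty closed subinterval of $[0,1]$. If $(c,m,x)$ is
regular, then its length is $m_x\{b(c,x)\}=m\{c\}$.

\subsection{Construction of $a$}\label{sec:a}

In Section \ref{sec:m} we shall construct $m\in P(H)$ such that
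\begin{itemize}
\item[$(*)$] for every $c\in H$ and $\mu_m$-almost all $x$, the
  interval $I(c,m,x)$ contains an $x$-random number.
\end{itemize}
We first show how the theorems follow.

\begin{proof}[Proof of Theorem \ref{measure}]
  Put $\mu=\mu_m$ and let $f$ be invariant and $\mu$-measurable.
  Replace $f$ with a Borel function which agrees with it almost
  everywhere. Then $F(x)=x\oplus f(x)$ satisfies (\ref{inv}). Take $c$
  from Lemma \ref{point}.

  Let $x$ compute $p_m$, make $(c,m,x)$ regular, and satisfy the
  conclusions of Lemma \ref{point} and of $(*)$ for this $c$. Almost
  every $x$ does. Write $b=b(c,x)$. By Lemmas \ref{point} and
  \ref{regular},
  $$F(x)\eqT x\oplus b\quad\mbox{and}\quad x\mbox{ computes }m_x.$$
  There are two cases, and they do not depend on $x$.

  \smallskip\noindent\textbf{Case 1}. Suppose $m\{c\}>0$. Then $b$ is
  an atom of $m_x$. Fix $\sigma\subseteq b$ with
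  $m_x\{b\}>m_x[\sigma]/2$. For $n\geq|\sigma|$, the string $b\har n$
  is the only extension $\tau$ of $\sigma$ of length $n$ with
  $m_x[\tau]>m_x[\sigma]/2$. So $b\leT x$, and $f(x)\leT x$.

  \smallskip\noindent\textbf{Case 2}. Suppose $m\{c\}=0$. Then
  $I(c,m,x)$ consists of a single number $a$, which is $x$-random by
  $(*)$. The intervals $J(b\har n,m_x)$ shrink to $a$, so
  $a\leT x\oplus b$. The endpoints of all intervals $J(\sigma,m_x)$ are
  computable from $x$, so $a$ is not one of them. Hence $b\har n$ is
  the only string $\sigma$ of length $n$ such that $a$ lies in the
  interior of $J(\sigma,m_x)$, and $x\oplus a$ can find it. Thus
  $x\oplus f(x)\eqT x\oplus b\eqT x\oplus a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
  Let $G_0=\{x:f(x)\leT x\}$, and let $G_1$ be the set of those $x$ for
  which $x\oplus f(x)$ is a random extension of $x$. These sets are
  disjoint and closed under Turing equivalence. They are Borel, since a
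  witness $a$ for $x\in G_1$ is computable from $x\oplus f(x)$. By
  Martin's cone theorem for Borel sets \cite{Mar1,Mar2}, each of them
  contains a cone or is disjoint from a cone. By Theorem \ref{measure},
  their union meets every cone. So exactly one of them contains a cone.

  The proof of Theorem \ref{measure} uses only
  $\mathrm{ZF}+\mathrm{DC}$. Under $\mathrm{AD}$ every function is
  $\mu$-measurable and the cone theorem holds for all invariant sets,
  so the same argument applies.
\end{proof}

\subsection{Construction of the measure $m$}\label{sec:m}

It remains to find $m$ satisfying $(*)$. For $c\in H$, $m\in P(H)$ and
$x\in X$ put
$$T(c,m,x)=\min\{\mathbf t(x,a):a\in I(c,m,x)\},\qquad
t(c,m)=\int T(c,m,x)\,d\mu_m(x).$$
The minimum exists, and $T$ is Borel, because $\mathbf t$ is lower
semicontinuous and the endpoints of $I(c,m,x)$ are Borel functions. If
$t(c,m)$ is finite, then so is $T(c,m,x)$ for $\mu_m$-almost all $x$.
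Hence it is enough to find one $m$ which belongs to all the sets
$$L_c=\{m\in P(H):t(c,m)\leq1\},\qquad c\in H.$$

\begin{claim}
  Each $L_c$ is closed.
\end{claim}

\begin{proof}
  First we check that $T(c,\cdot,\cdot)$ is lower semicontinuous at
  $(m,x)$ whenever $(c,m,x)$ is regular. Let $(m_k,x_k)\to(m,x)$, and
  let $a_k\in I(c,m_k,x_k)$ attain the minimum. Passing to a
  subsequence on which $T(c,m_k,x_k)$ tends to its lower limit, we may
  also assume that $a_k\to a$. Let $\sigma\subseteq b(c,x)$. By Lemma
  \ref{regular}(c), we have $\sigma\subseteq b(c,x_k)$ for large $k$,
  and the endpoints of $J(\sigma,(m_k)_{x_k})$ converge to those of
  $J(\sigma,m_x)$. So $a\in J(\sigma,m_x)$. Hence $a\in I(c,m,x)$, and
  $$T(c,m,x)\leq\mathbf t(x,a)\leq\liminf_k\mathbf t(x_k,a_k)
  =\liminf_kT(c,m_k,x_k).$$

  Let $T_*$ be the largest lower semicontinuous function on
  $P(H)\times X$ below $T(c,\cdot,\cdot)$. We have just seen that for
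  each $m$ the two functions agree at $(m,x)$ for $\mu_m$-almost all
  $x$. So $t(c,m)$ is the integral of $T_*$ with respect to
  $\delta_m\times\mu_m$, where $\delta_m$ is the point mass at $m$.
  This measure depends continuously on $m$. Therefore $t(c,\cdot)$ is
  lower semicontinuous.
\end{proof}

\begin{claim}
  If $m$ has finite support, then $m\in L_c$ for some $c$ in its
  support.
\end{claim}

\begin{proof}
  Let $c_0,\ldots,c_n$ be the points of the support, with masses
  $w_0,\ldots,w_n$. For $\mu_m$-almost every $x$ all triples
  $(c_i,m,x)$ are regular. Then the intervals $I(c_i,m,x)$ have lengths
  $w_i$ and disjoint interiors, so
  $$\sum_{i\leq n}w_iT(c_i,m,x)\leq\int_0^1\mathbf t(x,a)\,da\leq1.$$
  Integrating over $x$, we get $\sum_iw_it(c_i,m)\leq1$. Since the
  $w_i$ are positive and add up to $1$, some $t(c_i,m)$ is at most $1$.
\end{proof}

Take distinct $c_0,\ldots,c_n\in H$ and consider the simplex of
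measures concentrated on these points. By the two claims, the sets
$L_{c_i}$ are closed, and each face of the simplex is covered by the
sets which correspond to its vertices. The
Knaster--Kuratowski--Mazurkiewicz lemma says that such sets have a
common point. So the family $\{L_c:c\in H\}$ has the finite
intersection property. As $P(H)$ is compact, some $m$ belongs to every
$L_c$, and this $m$ satisfies $(*)$.

\begin{thebibliography}{99}

\bibitem{AIMS} U. Andrews, G. Igusa, J. S. Miller and M. I. Soskova,
  \textit{Characterizing the continuous degrees}, Israel J. Math. 234
  (2019), 743--767.

\bibitem{BLR} M. Blum, M. Luby and R. Rubinfeld,
  \textit{Self-testing/correcting with applications to numerical
  problems}, J. Comput. System Sci. 47 (1993), 549--595.

\bibitem{DM} A. R. Day and J. S. Miller, \textit{Randomness for
  non-computable measures}, Trans. Amer. Math. Soc. 365 (2013),
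  3575--3591.

\bibitem{DR} A. R. Day and J. Reimann, \textit{Independence, relative
  randomness, and PA degrees}, Notre Dame J. Form. Log. 55 (2014),
  1--10.

\bibitem{DH} R. G. Downey and D. R. Hirschfeldt, \textit{Algorithmic
  Randomness and Complexity}, Springer, 2010.

\bibitem{DS} R. G. Downey and R. A. Shore, \textit{There is no degree
  invariant half-jump}, Proc. Amer. Math. Soc. 125 (1997), 3033--3037.

\bibitem{GKN} V. Gregoriades, T. Kihara and K. M. Ng, \textit{Turing
  degrees in Polish spaces and decomposability of Borel functions},
  arXiv:1410.1052.

\bibitem{HNS} D. R. Hirschfeldt, A. Nies and F. Stephan, \textit{Using
  random sets as oracles}, J. London Math. Soc. 75 (2007), 610--622.

\bibitem{JLSS} C. G. Jockusch, M. Lerman, R. I. Soare and R. M.
  Solovay, \textit{Recursively enumerable sets modulo iterated jumps
  and extensions of Arslanov's completeness criterion}, J. Symbolic
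  Logic 54 (1989), 1288--1323.

\bibitem{Kes} H. Kesten, \textit{Symmetric random walks on groups},
  Trans. Amer. Math. Soc. 92 (1959), 336--354.

\bibitem{Lac} A. H. Lachlan, \textit{Uniform enumeration operations},
  J. Symbolic Logic 40 (1975), 401--409.

\bibitem{Lev} L. A. Levin, \textit{Uniform tests of randomness}, Soviet
  Math. Dokl. 17 (1976), 337--340.

\bibitem{Lutz} P. Lutz, \textit{The Solecki dichotomy and the
  Posner--Robinson theorem are almost equivalent}, arXiv:2301.07259.

\bibitem{LS} P. Lutz and B. Siskind, \textit{Part 1 of Martin's
  Conjecture for order-preserving and measure-preserving functions},
  J. Amer. Math. Soc. 38 (2025), 319--367.

\bibitem{MSS} A. Marks, T. A. Slaman and J. R. Steel, \textit{Martin's
  conjecture, arithmetic equivalence, and countable Borel equivalence
  relations}, arXiv:1109.1875.

\bibitem{Mar1} D. A. Martin, \textit{The axiom of determinateness and
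  reduction principles in the analytical hierarchy}, Bull. Amer. Math.
  Soc. 74 (1968), 687--689.

\bibitem{Mar2} D. A. Martin, \textit{Borel determinacy}, Ann. of Math.
  102 (1975), 363--371.

\bibitem{Mil} J. S. Miller, \textit{Degrees of unsolvability of
  continuous functions}, J. Symbolic Logic 69 (2004), 555--584.

\bibitem{NU} \textit{On the nonuniversality of Turing equivalence},
  preprint, 2026, arXiv:2612.13960.

\bibitem{PS} J. Pawlikowski and M. Sabok, \textit{The Solecki dichotomy
  for functions with analytic graphs}, arXiv:0908.1544.

\bibitem{Popa} S. Popa, \textit{On the superrigidity of malleable
  actions with spectral gap}, J. Amer. Math. Soc. 21 (2008), 981--1000.

\bibitem{Sacks} G. E. Sacks, \textit{Degrees of Unsolvability}, second
  edition, Ann. of Math. Studies 55, Princeton University Press, 1966.

\bibitem{SS} T. A. Slaman and J. R. Steel, \textit{Definable functions
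  on degrees}, Cabal Seminar 81--85, Lecture Notes in Math. 1333,
  Springer, 1988, 37--55.

\bibitem{Sol} S. Solecki, \textit{Decomposing Borel sets and functions
  and the structure of Baire class 1 functions}, J. Amer. Math. Soc. 11
  (1998), 521--550.

\bibitem{Steel} J. R. Steel, \textit{A classification of jump
  operators}, J. Symbolic Logic 47 (1982), 347--358.

\bibitem{Ste} F. Stephan, \textit{Martin-L\"of random and PA-complete
  sets}, Logic Colloquium '02, Lecture Notes in Logic 27, 2006,
  342--348.

\bibitem{Zap} J. Zapletal, \textit{Descriptive set theory and definable
  forcing}, Mem. Amer. Math. Soc. 167 (2004), no. 793.

\end{thebibliography}

\end{document}
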